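\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\mathsf{opt}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\prob}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\eu}{\mathrm{e}}

\title{Constant Speed Suffices for Scheduling Packets with Deadlines on Arbitrary Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we show that a constant speedup suffices to schedule packets optimally on any store-and-forward network. Each link transmits one packet per time step, and buffers are unbounded. Each packet has a source, a destination, a release time, and a cost that is a nondecreasing function of its delivery time. Routes may be prescribed or left to the algorithm. At unit speed, even the number of deadlines that can be met is hard to approximate within a polynomial factor.

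We give a randomized offline algorithm, running in expected polynomial time, whose schedule uses speed $O(1)$ and has expected cost at most the unit-speed optimum. In particular, if all deadlines can be met at unit speed, then the algorithm meets all of them. The speeds previously known to suffice on arbitrary networks grow with the instance. The result extends the congestion-plus-dilation theorem of Leighton, Maggs and Rao from one common time window to a separate window for every packet. It rests on a combinatorial lemma that resembles the slab-cutting idea of Even, Medina and Ros\'en but works at all time scales simultaneously.
\end{abstract}

\paragraph{keywords.} Packet scheduling, deadlines, flow time, resource augmentation, randomized rounding, local lemma.

\section{Introduction}

In this paper we study the scheduling of packets with individual release times and deadlines on an arbitrary network. When all packets have the same release time and the same deadline, the problem is understood up to a constant factor. If they can be delivered on time, then a schedule that does so on a network faster by a constant factor can be found efficiently~\cite{LMR,LMRicha,ST}. With individual time windows, the optimal throughput of $M$ packets cannot be approximated within $M^{1-\varepsilon}$ at unit speed, unless $\mathrm{NP}=\mathrm{ZPP}$~\cite{AKRR}. Randomized rounding~\cite{RT} restores the optimum at speed $O(\log N/\log\log N)$, where $N$ is the size of the time-indexed linear program. The question is whether a constant speed suffices for individual windows as well.

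We prove that it does, for every network and every objective that is a sum of nondecreasing functions of the delivery times. This covers meeting all deadlines, weighted throughput, and weighted flow time. To the best of our knowledge, constant speed was not known to suffice on arbitrary networks for any of these three objectives.

The difficulty is the interaction between time scales. The known methods resolve collisions by random delays, and packets with longer windows receive longer delays. Such delays can bring together traffic of many scales that the optimal schedule kept apart. One can partition the packets into classes by scale, as in~\cite{RR,EMR}, but then every class needs its own share of the speed. On a line without deadlines, Even, Medina and Ros\'en~\cite{EMR} need only four classes, since the smallest scale splits into tiles that are solved by exhaustive search. A general network does not split in this way.

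Our approach resembles the key lemma of~\cite{EMR}. Its proof divides time into slabs, cuts each path at a slab boundary, and replaces the remainder by a path that never waits. A parity rule keeps the replacements away from the retained parts. We also cut paths at slab boundaries and reschedule what was cut, but we use slabs of all scales and cut only where the paths are crowded. Lemma~\ref{lem:lift} shows that the remaining moves have constant congestion, and that the portions cut from a slab of width $\rho$ use each link at most $\rho^{1/8}$ times. These portions are so light that all scales can share a constant amount of extra speed.

We emphasize that the algorithm is offline, that buffers are unbounded, and that the constant is large. We have not tried to optimize it.

\subsection{Related Work}

Leighton, Maggs and Rao~\cite{LMR} proved that packets with given routes can be delivered in time linear in the congestion plus the dilation. The theorem was made algorithmic in~\cite{LMRicha}; see also~\cite{Roth}. Srinivasan and Teo~\cite{ST} added the choice of routes. Andrews et al.~\cite{AFHLZ} obtained individual delay bounds for sessions that inject packets at fixed rates along fixed routes. Andrews and Zhang~\cite{AZ} allowed sessions to have arbitrary delay requirements, which they meet up to a factor that depends on the rates and on the network size.

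Deadlines without a speedup were studied on lines in~\cite{ARSU}, and on trees and meshes in~\cite{AKRR}. R\"acke and Ros\'en~\cite{RR} gave a $\log^*$-type approximation on lines. For lines with bounded buffers and no deadlines, a constant approximation is given in~\cite{EMR} when buffer and link capacities are comparable. On general networks with stochastic arrivals, Tsanikidis and Ghaderi~\cite{TG} obtain nearly optimal throughput when link capacities are at least logarithmic in the route length.

Flow time has been studied online on lines~\cite{ABC,BFLSS} and on trees, where Im and Moseley~\cite{IM} achieve a constant ratio with constant speed. For file transfers in general networks, Goel et al.~\cite{GHPT} achieve optimal total flow time online with a logarithmic increase in capacity.

Several of our tools are borrowed. As in~\cite{RR,EMR}, plain rounding handles the largest scale, and exhaustive search is confined to very small scales. Lemma~\ref{lem:light} is the random-delay recursion of~\cite{LMR}, with new packets joining at intermediate scales as in~\cite{AFHLZ}. Counting through a maximal disjoint family is a device of Erd\H{o}s and Tetali~\cite{ET}, and our clusters resemble the hierarchies of sparse errors of G\'acs~\cite{Gacs}. We also use the filtering of Lin and Vitter~\cite{LV}, and the fact that resampling roughly preserves the sampling distribution~\cite{HSS}.

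\section{Preliminaries}

\subsection{Model and problem statement}

The network is a directed multigraph $G$ with $n$ nodes, whose edges are called \emph{links}. A link of larger capacity is represented by parallel links. There are $M$ packets. Packet $p$ has a source $a_p$, a destination $b_p\neq a_p$, a release step $t_p\in\mathbb{N}$, and a subgraph $G_p$ of links that it may use. A prescribed route is the case in which $G_p$ is a path. Any number of packets may wait at a node, so we assume that routes are simple paths.

In a schedule of \emph{speed} $s$, every time step consists of $s$ \emph{rounds}. In each round, a link carries at most one packet and a packet crosses at most one link. Packet $p$ is either rejected, or travels in $G_p$ from $a_p$ to $b_p$, starting no earlier than step $t_p$. Its \emph{delivery time} $D_p$ is the step in which it crosses its last link, and $D_p=\infty$ if it is rejected.

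\subparagraph*{The objective.}
Packet $p$ has a nondecreasing cost function $f_p:\mathbb{N}\cup\{\infty\}\to[0,\infty]$ that can be evaluated in polynomial time. The cost of a schedule is $\sum_p f_p(D_p)$. We denote by $\opt$ the least cost of a schedule of speed $1$, and assume that it is finite.

\subsection{Timed Paths and Fractional Schedules}

A \emph{move} is a pair $(e,t)$ of a link and a step. A \emph{timed path} for $p$ is a sequence $\pi$ of moves $(e_1,\tau_1),\ldots,(e_\ell,\tau_\ell)$, where $e_1,\ldots,e_\ell$ is a simple path from $a_p$ to $b_p$ in $G_p$ and $t_p\le\tau_1<\cdots<\tau_\ell$. Its delivery time is $D(\pi)=\tau_\ell$, and $\spn(\pi)$ is the interval of steps $[\tau_1,\tau_\ell]$. Rejection is represented by the empty timed path, whose delivery time is $\infty$.

A \emph{fractional schedule} $\mu$ gives each packet $p$ a probability distribution $\mu_p$ on its timed paths, such that
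\[
\sum_p\ \sum_{\pi\ni(e,t)}\mu_p(\pi)\le 1\qquad\text{for every move }(e,t).
\]
Its cost is $\sum_p\sum_\pi\mu_p(\pi)f_p(D(\pi))$. We assume that $\mu$ is listed explicitly, and let $N$ be an upper bound on its encoding size and on the length of every span. Appendix~\ref{app:lp} shows how to compute a fractional schedule of cost at most $\opt$ with polynomial $N$.

We use the following two theorems.

\begin{theorem}[\cite{LMR,LMRicha}]\label{thm:lmr}
There is a constant $\kappa$ with the following property. Given simple paths with at most $d$ links each, such that each link lies on at most $c$ of them, one can compute in expected polynomial time a schedule that sends one packet along each path within $\kappa(c+d)$ rounds.
\end{theorem}

\begin{theorem}[Moser and Tardos~\cite{MT}]\label{thm:mt}
Consider finitely many events determined by independent random variables. Let $\Gamma(A)$ be the set of other events that share a variable with $A$. Suppose that numbers $x(A)\in(0,1)$ satisfy $\prob{A}\le x(A)\prod_{A'\in\Gamma(A)}(1-x(A'))$ for every $A$. Sample all variables and, while some event holds, resample the variables of any one such event. Then the expected number of resamplings of $A$ is at most $x(A)/(1-x(A))$.
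\end{theorem}

In particular, if $|\Gamma(A)|\le d$ and $\eu(d+1)\prob{A}\le1$ for all $A$, where $d\ge 1$, then one can take $x(A)=1/(d+1)$.

\subsection{Slabs, Orders, and Clusters}

\subparagraph*{Parameters.}
The slab widths $\rho_i$ and the cluster sizes $k_i$ are
\begin{align*}
\rho_0&=1, & \rho_1&=2^{64}, & \rho_{i+1}&=\rho_i^{\,2^{i+5}}\quad(i\ge1),\\
k_0&=2^{23}, & k_1&=2^{23}, & k_i&=m_ik_{i-2},\ \text{ where } m_i=2^{2i+13}\quad(i\ge2).
\end{align*}
By induction, $\log_2\rho_i=2^{(i^2+9i+2)/2}$ for $i\ge1$, and $k_i\le2^{i^2+7i+23}$. It follows that
\begin{equation}\label{eq:par}
\rho_{i+2}^4=\rho_i^{m_i},\qquad k_i\le\rho_{i-1},\qquad \rho_{i-2}^2\le\rho_{i-1}\qquad(i\ge2).
\end{equation}
Since $\rho_1\rho_3^4=2^{64+2^{21}}$ and $4^{k_0-1}/(k_0-1)!\le2^{-(k_0-1)}$, we also have
\begin{equation}\label{eq:base}
\rho_1\cdot\frac{4^{k_0-1}}{(k_0-1)!}\le\rho_3^{-4}.
\end{equation}
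Let $I$ be the least integer such that $I\ge2$ and $\rho_I\ge\ln N$.

\subparagraph*{Slabs and orders.}
An \emph{$i$-slab} is an interval of steps $[j\rho_i,(j+1)\rho_i)$, where $j\in\mathbb{N}$. Any two slabs are nested or disjoint. The \emph{order} of a move $(e,t)$ of a timed path $\pi$ is the largest $i\le I$ such that the $i$-slab containing $t$ lies inside $\spn(\pi)$.

\begin{observation}\label{obs:order}
Let $\pi$ be a nonempty timed path.
\begin{enumerate}[(a)]
\item Let $F$ be an $i$-slab, where $i\le I$. If $F\subseteq\spn(\pi)$, then all moves of $\pi$ in $F$ have the same order, which is at least $i$. Otherwise, all of them have order less than $i$.
\item For $i<I$, the moves of $\pi$ of order at most $i$ occupy at most $2\rho_{i+1}$ steps.
\end{enumerate}
\end{observation}
\begin{proof}
Part (a) holds because slabs are nested. For (b), the $(i+1)$-slab of such a move meets the span but does not lie inside it. It therefore contains one of the two ends of the span.
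\end{proof}

\subparagraph*{Traces and clusters.}
A \emph{trace} assigns to each packet a subset of the moves of one of its timed paths.

\begin{definition}\label{def:cluster}
Let $X$ be a trace and let $F$ be an $i$-slab. For $i\in\{0,1\}$, an \emph{$i$-cluster of $X$ in $F$} is a set of $k_i$ packets that have a common move $(e,t)$ in $X$, with $t\in F$.

For $i\ge2$, it is the union of $m_i$ pairwise disjoint $(i-2)$-clusters of $X$, each in some $(i-2)$-slab inside $F$, subject to the following condition: for some link $e$, each of the $m_i$ clusters has a member with a move of $X$ on $e$ during $F$.
\end{definition}

An $i$-cluster in $F$ has $k_i$ members, and each of them has a move in $F$. Whether a set is a cluster in $F$ depends only on the moves of its members in $F$, and a cluster remains one if moves are added to the trace.

Let $H(X,F)$ be the graph in which two packets are adjacent if they have moves of $X$ on a common link during $F$.

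\begin{observation}\label{obs:cluster}
\begin{enumerate}[(a)]
\item An $i$-cluster of $X$ in $F$ induces a connected subgraph of $H(X,F)$ of diameter at most $2^i$.
\item Any $k_i$ packets that have a common move in $X$ form an $i$-cluster.
\item If no $k_i$ packets have a common move in $X$, and $F$ is a $j$-slab, then every degree in $H(X,F)$ is less than $\rho_j^2k_i$.
\end{enumerate}
\end{observation}
\begin{proof}
Parts (a) and (b) follow by induction on $i$; for (a), use $2\cdot2^{i-2}+1\le2^i$. For (c), a packet uses at most $\rho_j$ links during $F$, and fewer than $\rho_jk_i$ packets use each of them during $F$.
\end{proof}

\section{Outline of our Algorithm}

The algorithm samples one timed path per packet from a fractional schedule. The paths overload some links, and a packet with a long span cannot expect to avoid all overloads. We ask only for the following weaker property.

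\begin{definition}
Timed paths $\pi_1,\ldots,\pi_M$ are \emph{sparse} if, for every $i<I$, the trace formed by their moves of order at most $i$ has no $i$-cluster.
\end{definition}

In Section~\ref{sec:sparse} we schedule the moves of order less than $I$ of any sparse paths at constant speed. In Section~\ref{sec:round} we show how to sample sparse paths, schedule the moves of order $I$, and prove the following.

\begin{theorem}\label{thm:round}
There are an absolute constant $s$ and a randomized algorithm that, given a fractional schedule $\mu$, computes in expected time polynomial in $N$ a schedule of speed $s$ such that
\[
\prob{D_p\le t}\ \ge\sum_{\pi:\,D(\pi)\le t}\mu_p(\pi)\qquad\text{for every packet $p$ and every step $t$.}
\]
\end{theorem}

The cost functions are nondecreasing, so the expected cost of this schedule is at most the cost of $\mu$. Together with Lemma~\ref{lem:lp} in Appendix~\ref{app:lp}, this gives our result.

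\begin{theorem}[Main Result]\label{thm:main}
There are an absolute constant $s$ and a randomized algorithm that, on every network, computes in expected polynomial time a schedule of speed $s$ whose expected cost is at most $\opt$.
\end{theorem}

\begin{corollary}
On every network, the following can be achieved at speed $s$ in expected polynomial time.
\begin{enumerate}[(a)]
\item Meeting all deadlines with probability $1$, whenever they can all be met at speed $1$.
\item Delivering on time an expected weight that is at least the optimum at speed $1$.
\item An expected total weighted flow time that is at most the optimum at speed $1$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), let $f_p$ be $0$ up to the deadline and $\infty$ after it. For (b), let it be $0$ up to the deadline and the weight of $p$ after it. For (c), let $f_p(t)$ be the weight of $p$ times $t-t_p+1$, with $f_p(\infty)=\infty$.
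\end{proof}

\section{Scheduling Algorithm for Sparse Paths}\label{sec:sparse}

Throughout this section the timed paths $\pi_1,\ldots,\pi_M$ are fixed. Suppose that a slab $F$ lies inside $\spn(\pi_p)$ and contains a move of $\pi_p$. The set of all moves of $\pi_p$ in $F$ is called the \emph{job} $(p,F)$; we say that it is a job \emph{of $F$}. Its links form a subpath of the route of $p$. To \emph{execute} the job is to send $p$ along this subpath during $F$, with any timing. The position of $p$ at the two boundaries of $F$ is then the same as in $\pi_p$.

\subsection{Lifting Jobs out of Slabs}

In this section we prove that few jobs need to be lifted out of sparse paths in order to leave constant congestion. A group of packets that travel together collides with every packet that it meets, so it would be too expensive to lift one packet per collision. We therefore lift as much of a cluster as the spans allow, and we treat the wide slabs first.

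\begin{lemma}\label{lem:lift}
If $\pi_1,\ldots,\pi_M$ are sparse, then their moves of order less than $I$ can be partitioned, in polynomial time, into \emph{direct moves} and jobs such that:
\begin{enumerate}[(i)]
\item Every move $(e,t)$ is a direct move of fewer than $2k_0$ packets.
\item Every job is a job of an $i$-slab with $2\le i<I$. For every such slab $F$ and every link $e$, at most $\rho_i^{1/8}$ jobs of $F$ use $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat even and odd orders separately. Fix $\alpha\in\{0,1\}$, and let $X$ be the trace of the moves whose order is less than $I$ and has parity $\alpha$. Let $i_0$ be the largest integer less than $I$ with parity $\alpha$. Since the paths are sparse, $X$ has no $i_0$-cluster.

We run phases $i=i_0,i_0-2,\ldots,\alpha+2$; there are none if $i_0=\alpha$. Phase $i$ starts with a trace that has no $i$-cluster, and removes jobs of $i$-slabs until the trace has no $(i-2)$-cluster. At the end $X$ has no $\alpha$-cluster, so fewer than $k_0$ packets have any given move. We declare the remaining moves direct, and the two parities together give (i).

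Consider phase $i$, and let $Y$ be the value of $X$ when it starts. Call a packet $p$ \emph{long} in an $i$-slab $F$ if $F\subseteq\spn(\pi_p)$, and \emph{short} in $F$ otherwise. The phase repeats the following operation as long as $X$ has an $(i-2)$-cluster $Q$.
\begin{quote}
Let $F$ be the $i$-slab that contains the slab of $Q$. \emph{Record} $Q$ for $F$. For every member $p$ of $Q$ that is long in $F$, remove from $X$ the moves of $p$ in $F$.
\end{quote}
Every recorded cluster is also a cluster of $Y$.

We first show that $Q$ has a long member. By Observation~\ref{obs:order}(a), the moves of a short packet in $F$ have order less than $i$. Those that belong to $Y$ have parity $\alpha$, and hence order at most $i-2$. If all members of $Q$ were short, then $Q$ would be an $(i-2)$-cluster of the moves of order at most $i-2$. This contradicts sparsity.

Next we show that the moves removed from a long member $p$ are exactly the job $(p,F)$. The packet has a move of $X$ in $F$, and all moves of $\pi_p$ in $F$ have the same order. So all of them were initially in $X$. An earlier removal for $p$ took all its moves in a slab that either contains $F$ or is disjoint from $F$, and the first case is impossible. After the present removal $p$ has no move in $F$. Hence a long packet belongs to at most one cluster recorded for $F$.

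A short packet $q$ may belong to several clusters recorded for $F$. We claim that their number is at most
\[
\sigma\triangleq2\rho_{i-1}\cdot\left(\rho_{i-2}^2k_i\right)^{2^{i-2}}.
\]
The moves of $q$ in $Y$ during $F$ have order at most $i-2$. By Observation~\ref{obs:order}(b), they meet at most $2\rho_{i-1}$ of the $(i-2)$-slabs inside $F$. Fix one such slab $F'$. By Observation~\ref{obs:cluster}(a), a recorded cluster in $F'$ that contains $q$ lies in the ball of radius $2^{i-2}$ around $q$ in $H(Y,F')$. Since $Y$ has no $i$-cluster, Observation~\ref{obs:cluster}(b,c) implies that this ball has at most $(\rho_{i-2}^2k_i)^{2^{i-2}}$ vertices. Each of these recorded clusters has a long member that belongs to none of the others. The claim follows.

Now fix $F$ and a link $e$. Let $\mathcal{Q}$ be the family of clusters recorded for $F$ that have a member with a move of $Y$ on $e$ during $F$. Take a maximal pairwise disjoint subfamily of $\mathcal{Q}$. It has fewer than $m_i$ clusters, since otherwise $Y$ has an $i$-cluster in $F$. It therefore covers fewer than $k_i$ packets, and by maximality every cluster of $\mathcal{Q}$ contains one of them. Thus $|\mathcal{Q}|\le k_i\sigma$.

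Every job of $F$ that uses $e$ comes from a member of a cluster of $\mathcal{Q}$. By~\eqref{eq:par}, the number of such jobs is at most
\[
k_{i-2}\,k_i\,\sigma\ \le\ 2\rho_{i-1}^3\cdot\rho_{i-1}^{\,2^{i-1}}\ \le\ \rho_{i-1}^{\,2^{i+1}}\ =\ \rho_i^{1/8}.
\]
Jobs of $i$-slabs are created only for the parity of $i$, so (ii) holds.

Finally, every operation removes at least one move, and clusters can be found in polynomial time (Appendix~\ref{app:find}).
\end{proof}

\subsection{The Algorithm for Lifted Jobs}

The lifted jobs of all scales are executed together, in a constant number of rounds per step.

\begin{lemma}\label{lem:light}
Given jobs that satisfy Lemma~\ref{lem:lift}(ii), one can compute in expected polynomial time a schedule of speed $18$ that executes all of them.
\end{lemma}

\begin{proof}
A \emph{task} of a slab is a simple path that has to be traversed during that slab. Initially the tasks are the jobs. For $i=I-1,\ldots,1$, we cut each task of an $i$-slab into tasks of $(i-1)$-slabs. We maintain the following invariant. When level $i$ is reached, each task of an $i$-slab has at most $(1+2^{-i})\rho_i$ links, and at most $\rho_i^{1/4}$ tasks of any one $i$-slab use any one link. This holds for $i=I-1$.

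Fix an $i$-slab $F$ and write $\rho=\rho_i$. The slab consists of $u=\rho/\rho_{i-1}$ consecutive $(i-1)$-slabs $F_1,\ldots,F_u$. We have $u\ge\rho^{3/4}\ge2^{i+1}\sqrt{\rho}$. Cut each task of $F$ into consecutive pieces of $(1+2^{1-i})\rho_{i-1}$ links, where the last piece may be shorter. Both this length and $\sqrt{\rho}$ are integers. The number of pieces of a task is at most
\[
\left\lceil u\cdot\frac{1+2^{-i}}{1+2^{1-i}}\right\rceil\le u\left(1-2^{-i-1}\right)+1\le u-\sqrt{\rho}+1 .
\]
Each task chooses a delay $\delta$ independently and uniformly from $\{0,\ldots,\sqrt{\rho}-1\}$. Its $j$th piece becomes a task of $F_{\delta+j}$.

For a link $e$ and an index $j$, consider the event that at least $10$ pieces containing $e$ are assigned to $F_j$. At most $\rho^{1/4}$ tasks use $e$, and each contributes with probability at most $\rho^{-1/2}$. So the event has probability at most $(\rho^{1/4}\rho^{-1/2})^{10}=\rho^{-5/2}$. It depends on at most $\rho^{1/4}$ delays, and each delay affects at most $2\rho\cdot u\le2\rho^2$ events. Since $\eu(2\rho^{9/4}+1)\rho^{-5/2}\le1$, Theorem~\ref{thm:mt} finds delays for which none of the events holds. There are polynomially many events, because $\rho\le\max\{2^{64},\ln N\}$.

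Thus each $(i-1)$-slab receives at most $9$ pieces per link. If $i\ge2$, then it also has at most $\rho_{i-1}^{1/8}$ jobs of its own per link. As $\rho_{i-1}^{1/8}+9\le\rho_{i-1}^{1/4}$, the invariant holds at level $i-1$.

After level $1$, every task belongs to a single step and has at most two links, and each link is used by at most $9$ tasks of that step. The tasks cross their first links in $9$ rounds and their second links in $9$ more. The pieces of a task were always assigned to successive slabs, so every job is traversed in order and within its slab.
\end{proof}

\section{Scheduling Algorithm for Fractional Schedules}\label{sec:round}

In this section we prove Theorem~\ref{thm:round}.

\subsection{The Algorithm}\label{sec:alg}

\begin{enumerate}
\item\label{st:half} For each $p$, sort the support of $\mu_p$ by delivery time. Keep the earliest half of the probability mass, splitting the mass of one path if necessary. Double it to obtain a distribution $\nu_p\le2\mu_p$.
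\item\label{st:sample} Sample $\pi_p$ from $\nu_p$, independently for all $p$. While a bad pattern occurs, resample the paths of its packets (see Section~\ref{sec:resample}).
\item\label{st:lift} Partition the moves of order less than $I$ into direct moves and jobs (Lemma~\ref{lem:lift}), and schedule these jobs (Lemma~\ref{lem:light}).
\item\label{st:top} Group the moves of order $I$ into jobs of $I$-slabs, and schedule the jobs of each $I$-slab by Theorem~\ref{thm:lmr}.
\item\label{st:merge} In every step, give separate rounds to the direct moves and to the two schedules of jobs.
\end{enumerate}

\subsection{The Weight of Clusters}

\subparagraph*{Notation.}
A \emph{choice} is a pair $(p,\pi)$, where $\pi$ is a nonempty path in the support of $\nu_p$. Its \emph{weight} is $w(p,\pi)\triangleq2\nu_p(\pi)$. Since $\nu_p\le2\mu_p$,
\begin{equation}\label{eq:load}
\text{the choices that contain any given move have total weight at most }4.
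\end{equation}
A \emph{pattern} $B$ is a set of choices of distinct packets, and $w(B)$ is the product of their weights. The pattern \emph{occurs} if $\pi_p=\pi$ for all $(p,\pi)\in B$. Under independent sampling this has probability $2^{-|B|}w(B)$. We call $B$ an \emph{$i$-pattern in $F$} if its packets form an $i$-cluster in $F$ of the trace that consists of all moves of its paths.

\begin{lemma}\label{lem:weight}
For every $i\ge0$, every $i$-slab $F$, and every choice $(p,\pi)$, the $i$-patterns in $F$ that contain $(p,\pi)$ have total weight at most $w(p,\pi)\cdot\rho_{i+2}^{-4}$.
\end{lemma}

\begin{proof}
The proof is by induction on $i$. For $i\in\{0,1\}$, the common move is one of the at most $\rho_1$ moves of $\pi$ in $F$. By~\eqref{eq:load}, the sets of $k_0-1$ further choices that contain this move have total weight at most $4^{k_0-1}/(k_0-1)!$. The bound follows from~\eqref{eq:base}.

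Let $i\ge2$, and write $\rho=\rho_i$. A \emph{part} is an $(i-2)$-pattern in an $(i-2)$-slab inside $F$. There are at most $\rho$ such slabs. By the induction hypothesis, the parts that contain a given choice have total weight at most $\rho^{-3}$ times the weight of that choice.

By~\eqref{eq:load}, the choices that use a given link $e$ during $F$ have total weight at most $4\rho$. Hence the parts with a member that uses $e$ during $F$ have total weight at most $4\rho^{-2}\le\rho^{-1}$.

An $i$-pattern in $F$ that contains $(p,\pi)$ is determined by three items: the part that contains $(p,\pi)$, a link $e$ that this part uses during $F$, and $m_i-1$ further parts that use $e$ during $F$. Given the first part, there are at most $k_{i-2}\rho\le\rho^2$ options for $e$. The weight of the pattern is the product of the weights of its parts, so the total weight is at most
\[
w(p,\pi)\rho^{-3}\cdot\rho^2\cdot\rho^{-(m_i-1)}=w(p,\pi)\rho^{-m_i}=w(p,\pi)\rho_{i+2}^{-4}.\qedhere
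\]
\end{proof}

\subsection{Resampling}\label{sec:resample}

\begin{definition}
A pattern is \emph{bad} if one of the following holds.
\begin{enumerate}[(A)]
\item For some $i<I$, its packets form an $i$-cluster of the trace that consists of the moves of order at most $i$ of its paths.
\item It has $32\rho_I+1$ choices, all of which use a common link during a common $I$-slab.
\end{enumerate}
\end{definition}

A choice can take part in a bad pattern of type (A) only near the two ends of its span. This is why the next bound does not depend on the length of the span.

\begin{lemma}\label{lem:bad}
The bad patterns that contain a choice $(p,\pi)$ have total weight at most $\nu_p(\pi)/8$.
\end{lemma}

\begin{proof}
A bad pattern of type (A) is an $i$-pattern in a slab $F$ in which $\pi$ has a move of order at most $i$. By Observation~\ref{obs:order}(b), there are at most $2\rho_{i+1}$ such $i$-slabs. By Lemma~\ref{lem:weight}, type (A) contributes at most
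\[
w(p,\pi)\sum_{i\ge0}2\rho_{i+1}\rho_{i+2}^{-4}\le w(p,\pi)/32 .
\]
For type (B), the link and the slab are determined by one of the at most $N$ moves of $\pi$. Put $r=32\rho_I$. By~\eqref{eq:load} and $\rho_I\ge\ln N$, the contribution is at most
\[
w(p,\pi)\,N\,\frac{(4\rho_I)^r}{r!}\le w(p,\pi)\,N\left(\frac{\eu}{8}\right)^r\le w(p,\pi)\,N\eu^{-r}\le w(p,\pi)/32 .
\]
The sum is at most $w(p,\pi)/16=\nu_p(\pi)/8$.
\end{proof}

\begin{lemma}\label{lem:sample}
Stage~\ref{st:sample} takes expected polynomial time. Its output paths are sparse, and at most $32\rho_I$ of them use any link during any $I$-slab. Moreover, $\pi_p$ lies in the support of $\nu_p$, and $\prob{\pi_p=\pi}\ge\nu_p(\pi)/2$ for every $p$ and $\pi$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:mt} to the events that bad patterns occur, with $x(B)=w(B)$. Summing Lemma~\ref{lem:bad} over $\pi$ shows that the bad patterns involving any one packet have total weight at most $1/8$. Hence
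\[
x(B)\prod_{B'\in\Gamma(B)}(1-x(B'))\ \ge\ w(B)\,(7/8)^{|B|}\ \ge\ 2^{-|B|}w(B)=\prob{B\text{ occurs}}.
\]
So $B$ is resampled at most $2w(B)$ times in expectation, and the expected total number of resamplings is at most $M/4$.

The bad patterns are never listed. An occurring pattern of type (B) is found by counting, and one of type (A) is found as in Appendix~\ref{app:find}. When none occurs, the paths have the two stated properties.

Finally, fix $p$ and $\pi$. The first sample of $p$ equals $\pi$ with probability $\nu_p(\pi)$. In that case it can change only when a bad pattern containing $(p,\pi)$ is resampled, which never happens if $\pi$ is empty. By Lemma~\ref{lem:bad}, the expected number of such resamplings is at most $\nu_p(\pi)/4$. Therefore $\prob{\pi_p=\pi}\ge\frac34\nu_p(\pi)$.
\end{proof}

\subsection{Speed and Delivery Times}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
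We go through the stages of Section~\ref{sec:alg}.

Stages~\ref{st:half} and~\ref{st:sample} determine the paths. Let $\theta$ be the largest delivery time in the support of $\nu_p$. The distribution $\mu_p$ is the sum of $\nu_p/2$ and a mass of $1/2$ on paths with delivery time at least $\theta$. By Lemma~\ref{lem:sample}, the distribution of $\pi_p$ is the sum of $\nu_p/2$ and a mass of $1/2$ on paths with delivery time at most $\theta$. Consequently, for every step $t$,
\begin{equation}\label{eq:dom}
\prob{D(\pi_p)\le t}\ge\sum_{\pi:\,D(\pi)\le t}\mu_p(\pi).
\end{equation}

Stage~\ref{st:lift} applies because the paths are sparse. Its direct moves are performed in their own steps, using $2k_0$ rounds per step. Its jobs use $18$ rounds per step.

In Stage~\ref{st:top}, Observation~\ref{obs:order}(a) shows that the moves of order $I$ split into jobs of $I$-slabs. The jobs of one slab have at most $\rho_I$ links each, and at most $32\rho_I$ of them use any link. Theorem~\ref{thm:lmr} executes them in $33\kappa\rho_I$ rounds, which is $\lceil33\kappa\rceil$ rounds per step.

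Stage~\ref{st:merge} thus uses speed $s=2k_0+18+\lceil33\kappa\rceil$, and no link carries two packets in one round. It remains to check that the parts of each path fit together. Every move of $\pi_p$ is direct or belongs to exactly one job, and a job contains all moves of $\pi_p$ in its slab. So the slabs of the jobs of $p$ are pairwise disjoint, and they contain no direct move of $p$. In each of these slabs, and in the step of each direct move, $p$ crosses the same links as $\pi_p$, in the same order. At all other times it waits.

Hence $p$ follows the route of $\pi_p$ and moves only during $\spn(\pi_p)$. It does not start before its release, and $D_p\le D(\pi_p)$. The theorem follows from~\eqref{eq:dom}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{Computing a Fractional Schedule}\label{app:lp}

\begin{lemma}\label{lem:lp}
One can compute in polynomial time a fractional schedule of cost at most $\opt$ in which every span has length at most $Mn$.
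\end{lemma}

\begin{proof}
We first bound the waiting times. Among the optimal schedules of speed $1$, take one that minimizes the sum of the steps of all moves. No link is idle while a packet waits to cross it, because that move could be advanced without increasing the cost. Each packet crosses a link at most once, so a packet waits at most $M-1$ steps for each link of its route. Every accepted packet $p$ is therefore delivered before step $t_p+Mn$.

For each $p$, build a space-time graph on the nodes $(v,t)$ with $t_p\le t\le t_p+Mn$. It has a waiting arc $(v,t)\to(v,t+1)$ for every node $v$, and an arc $(v,t)\to(v',t+1)$ for every link $(v,v')$ of $G_p$. Delete the arcs that leave copies of $b_p$.

Packet $p$ sends one unit of flow from $(a_p,t_p)$. Flow that ends at $(b_p,t+1)$ costs $f_p(t)$ per unit, and flow may instead be rejected at cost $f_p(\infty)$ per unit. Options of infinite cost are omitted. For every link $e$ and step $t$, the total flow of all packets on $e$ at step $t$ is at most $1$. This linear program has polynomial size, and the schedule above is a solution of cost $\opt$.

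Solve the program and decompose each flow into polynomially many paths. If the corresponding walk in $G$ returns to a node, then replace the moves between the two visits by waiting. This increases no load and no delivery time, and it yields the required distributions on timed paths.
\end{proof}

\section{Finding Clusters}\label{app:find}

Given a trace $X$ and an integer $i<I$, we find an $i$-cluster of $X$, or determine that there is none, in time polynomial in $N$.

If $k_i$ packets have a common move, then they form a cluster by Observation~\ref{obs:cluster}(b). Otherwise, consider each $i$-slab $F$ that contains a move. By Observation~\ref{obs:cluster}(a,c), a cluster in $F$ is a connected set of $k_i$ vertices in the graph $H(X,F)$, whose degrees are less than $\Delta=\rho_i^2k_i$. Such a set is the vertex set of a walk with fewer than $2k_i$ edges. So there are at most $M\Delta^{2k_i}$ candidates, and they can be enumerated.

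For each candidate we try all $k_i!$ orderings. An ordering determines a recursive partition into consecutive blocks of sizes $k_{i-2},k_{i-4},\ldots$. We test Definition~\ref{def:cluster} from the smallest blocks upwards, for every block and every slab of the matching width inside $F$. This takes time polynomial in $N$ and $\rho_i$.

Since $i<I$, we have $\rho_i\le\max\{2^{64},\ln N\}$. Also, $k_i\le2^{23}(\log_2\rho_i)^2$ for $i\ge1$. Hence $\Delta^{2k_i}\cdot k_i!\le\exp\bigl(O(1+(\log\log N)^3)\bigr)$, which is bounded by a polynomial in $N$.

\end{document}
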